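# Radiative friction for solitons of the cubic wave equation on the hyperbolic plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time motion of a slow soliton for the focusing cubic wave equation on $\mathbb H^2$. A soliton of speed $v$ feels a radiative drag of exact order $v^{1/2}e^{-\pi/(2v)}$. As a result, under a reflection symmetry and one condition removing the unstable mode, a perturbed moving soliton resolves into a free wave and a translate of the static soliton. Its speed tends to zero like $\pi/(2\log t)$, and it still escapes to infinity. No spectral or non-degeneracy hypothesis is made. The lower bound for the drag comes from a positivity property in Fourier space.

## 1. Introduction

We study a large solution of a Klein–Gordon equation in negative curvature, and show that its asymptotic behavior differs from the Euclidean one through an effect smaller than every power of its speed.

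### 1.1. Background on solitons and radiation

Dispersive estimates for Klein–Gordon equations on $\mathbb H^n$ were proved by Anker–Pierfelice [AP]. Following Sire–Sogge–Wang–Zhang [SSWZ], Dai–Wang [DW] obtained global Strichartz estimates on non-trapping asymptotically hyperbolic manifolds and deduced that small solutions scatter. For focusing equations, the next question is what happens near a soliton.

In $\mathbb R^n$, Lorentz invariance produces solitons of every speed less than one. Solutions that stay near the ground state scatter to one of them; see Nakanishi–Schlag [NS] for the cubic equation in $\mathbb R^3$. On curved backgrounds, Stuart [St] proved that concentrated solitons follow geodesics on finite time intervals. Exact travelling waves are known along bounded Killing fields [Mu]. Hyperbolic translations are unbounded, so the far tail of a rigidly moving soliton would be superluminal, and one expects it to radiate.

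Known results on radiation damping, such as Soffer–Weinstein [SW] and Bambusi–Cuccagna [BC], detect the damping at a finite order of perturbation theory. See also Fröhlich–Gang [FG] for the Cherenkov friction of a particle. Here the damping vanishes to all orders. The closest analogue is the logarithmic decay of small $\phi^4$ breathers, derived formally by Segur–Kruskal [SK]. For such equations, Gomide–Guardia–Seara–Zeng [GGSZ] exclude small breathers when a Stokes constant is nonzero. In our problem we prove both that the exponentially small term does not vanish and that it governs the dynamics for all large times.

### 1.2. Geometric setting and main result

Use Fermi coordinates $(x,\rho)\in\mathbb R^2$ along a geodesic of $\mathbb H^2$. The metric is $d\rho^2+\cosh^2\!\rho\,dx^2$, and $H=-\Delta$ has spectrum $[1/4,\infty)$. Consider
$$\partial_t^2u+Hu=u^3.\tag{1.1}$$
This is the equation of [DW, Theorem 1.2] with $n=2$, $\kappa=1/2$ and $p=3$. It is locally well posed in $\mathcal H=H^1\times L^2$, conserves energy, and has the static solutions
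$$Q=\frac{\sqrt2}{\cosh x\cosh\rho},\qquad Q_\xi=Q(x-\xi,\rho).$$
**All functions in this paper are even in $\rho$**, and solutions are real. Write $\vec u=(u,\partial_tu)$, and let $e^{tA_0}$ be the free propagator. With $\|F\|_{W^{s,r}}=\|H^{s/2}F\|_{L^r}$, set
$$\mathcal Y=W^{2,4/3}\times L^{4/3},\qquad \mathcal X=L^4\times W^{-2,4}.$$
Both $\mathcal Y$ and $\mathcal H$ embed in $\mathcal X$. The unstable direction of $Q$ is $\vec Y=c(Q^2,\sqrt2Q^2)$, with $c>0$ chosen so that $\|\vec Y\|_{\mathcal Y}=1$. We call a solution *trapped* if, throughout its forward lifespan, it stays in
$$\mathcal O=\Big\{\vec u:\inf_\xi\|\vec u-(Q_\xi,0)\|_{\mathcal X}<\delta_*\Big\}.$$

**Theorem 1.1.** *There are $\delta_*,\delta,\bar v>0$ with the following properties. Let $0<v_0\le\bar v$, and let $u$ solve (1.1) with data*
$$(Q,-v_0\partial_xQ)+\vec\psi,\qquad \vec\psi\in\mathcal Y\cap\mathcal H,\quad\|\vec\psi\|_{\mathcal Y}\le\delta v_0.$$

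*(i) If $u$ is trapped, it is global, and there are $\xi(t)$ and $\vec u_+\in\mathcal H$ such that, as $t\to\infty$,*
$$\|\vec u(t)-(Q_{\xi(t)},0)-e^{tA_0}\vec u_+\|_{\mathcal H}\to0,\tag{1.2}$$
$$\dot\xi(t)=\frac{\pi}{2\log t+3\log\log t+O(1)},\qquad \xi(t)=\frac{\pi t}{2\log t+3\log\log t+O(1)}.\tag{1.3}$$

*(ii) For every $\vec\psi_0\in\mathcal Y\cap\mathcal H$ with $\|\vec\psi_0\|_{\mathcal Y}\le\delta^2v_0$, there is $|\beta|\le\delta v_0/2$ such that the solution with $\vec\psi=\vec\psi_0+\beta\vec Y$ is trapped.*

**Remark 1.1.** The law (1.3) comes from the equation of motion $\dot v\approx-v^{1/2}e^{-\pi/(2v)}$. Thus a soliton resolution statement for (1.1) has to allow profiles that are asymptotically at rest and yet lie at distance of order $t/\log t$ from the origin.

**Remark 1.2.** The proof uses the explicit form of $Q$ and the reflection symmetry. We do not treat other masses, dimensions or powers.

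Several devices are borrowed. Positivity has been used to show that Stokes constants of maps do not vanish, for instance by Gelfreich–Sauzin [GS]. Damping the discrete spectrum artificially is an idea of Beceanu [Be], and the shooting argument is of the type used in [CMM].

Section 2 collects linear tools, two of which are proved in the Appendix. Section 3 constructs an approximate travelling wave, and Section 4 computes its drag. Section 5 gives a decay estimate near a slowly moving soliton. Theorem 1.1 is proved in Section 6. The decimal exponents below are convenient choices and have no intrinsic meaning.

## 2. Preparation

Write $F=\int\hat F(k,\rho)e^{ikx}\,dk$ and $D=-i\partial_x$. Set
$$h=\cosh\rho,\qquad N=(1+k^2)^{1/2},\qquad y=N/h,\qquad\theta=1+y^{-1/2}.$$
On the frequency $k$, the operator $H$ acts as $H_k=-\partial_\rho^2-\tanh\rho\,\partial_\rho+k^2h^{-2}$ in $L^2(h\,d\rho)$. Direct computation gives
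$$H_ky=y^3,\qquad h^{1/2}H_kh^{-1/2}=-\partial_\rho^2+\tfrac14+(k^2+\tfrac14)h^{-2}.\tag{2.1}$$
Define
$$R(k,\omega)=(H_k-(\omega+i0)^2)^{-1},\qquad\mathcal R_{k,\omega}F=y^{-1}R(k,\omega)(y^3F).$$

**Lemma 2.1.** *Let $|F|\le\theta^3$. The following statements hold uniformly in $k$ and $\omega$.*

*(a) We have $\mathcal R_{k,0}1=1$ and $|\mathcal R_{k,0}F|\lesssim1$. For $|\omega|\le1/2$, the kernels satisfy $\mathcal R_{k,\omega}\ge\mathcal R_{k,0}\ge0$.*

*(b) For $|\omega|\le0.43$ and $l\ge0$, we have $|(\omega\partial_\omega)^l(\mathcal R_{k,\omega}-\mathcal R_{k,0})F|\lesssim_l\omega^2\theta$.*

*(c) For $|k|\ge16$ and $|\omega|\le2$, we have $|\mathcal R_{k,\omega}F|\lesssim\theta$.*

*(d) For $k\ge16$, $1/2<\omega\le2$ and $\lambda=(\omega^2-1/4)^{1/2}$,*
$$\operatorname{Im}\langle R(k,\omega)y^3F,y^3F\rangle\approx N\lambda\Big|\int_0^\infty \mathsf e\,y^{5/2}F\,d\rho\Big|^2.$$
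*Here $\mathsf e$ is a real function independent of $F$. If $\rho_1>0$ is defined by $y(\rho_1)=8$, then $0<\mathsf e\le(8/y)^3$ on $[0,\rho_1]$, $|\mathsf e|\lesssim1+\rho-\rho_1$ on $[\rho_1,\infty)$, and $\mathsf e\ge1/2$ on $[\rho_1,\rho_1+1/\lambda]$.*

We measure Fourier transforms relative to that of the soliton:
$$\hat Q=q(k)/h,\qquad q(k)=2^{-1/2}\operatorname{sech}(\pi k/2),\qquad q*q*q=N^2q.$$
The last identity is $2\operatorname{sech}^3=\operatorname{sech}-\operatorname{sech}''$. It shows that $q(k_1)q(k_2)q(k_3)/(N^2q(k))$ is a probability density on $\{k_1+k_2+k_3=k\}$. Denote its expectation by $\mathbb E_k$, and put
$$B(f_1,f_2,f_3)(k,\rho)=\mathbb E_k\prod_{i=1}^3 f_i(k_i,\rho).$$
If $\hat F_i=\hat Qf_i$, then
$$\widehat{F_1F_2F_3}=\hat Qy^2B(f_1,f_2,f_3),\qquad R(k,\omega)\widehat{F_1F_2F_3}=\hat Q\,\mathcal R_{k,\omega}B(f_1,f_2,f_3).\tag{2.2}$$

Let $d=\sum|k_i|-|k|$, so that $d\ge2(|k_1|-|k|)_+$. The density above is comparable to $N^{-2}e^{-\pi d/2}$, and $q(k)\sim\sqrt2e^{-\pi|k|/2}$ at infinity. Integration gives three facts.

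- **(E1)** The $k_1$-marginal of $e^{1.55d}$ times this density is $O(N^{-1}e^{-c(|k_1|-|k|)_+})$. In particular, $\mathbb E_ke^{1.55d}\lesssim1$.
- **(E2)** As $|k|\to\infty$, the law of $k_1/k$ tends to $2(1-s)\,ds$ on $[0,1]$.
- **(E3)** The event $\max_i|k_i|\le\max(|k|/2,1)$ has probability bounded below.

We use the following dispersive estimate. For $2<r<\infty$ and $\sigma\ge2-4/r$,
$$\|H^{-\sigma/2}e^{it\sqrt H}\|_{L^{r'}\to L^r}\lesssim\langle t\rangle^{-3/2}.\tag{2.3}$$
For $|t|\le1$ this is the Sobolev inequality. For $|t|\ge1$ it is proved in [AP], and it also follows from [DW, Lemmas 3.2 and 4.2]. In particular, $\|e^{tA_0}\|_{\mathcal Y\to\mathcal X}\lesssim\langle t\rangle^{-3/2}$.

Let $L=H-3Q^2$ and $A_QW=(W_2,-LW_1)$. Let $P$ be the orthogonal projection onto $\operatorname{span}(Q^2,\partial_xQ)$, applied to each component.

**Lemma 2.2.** *The only eigenvalues of $L$ are $-2$ and $0$, with eigenspaces spanned by $Q^2$ and $\partial_xQ$. Moreover,*
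$$\|e^{tA_Q}(1-P)\|_{\mathcal Y\to\mathcal X}\lesssim\langle t\rangle^{-3/2}.$$

Finally, $\Pi_j$, $j\in\mathbb Z$, is a smooth partition of unity localizing to $|k-j|\le1$. We write
$$\varepsilon=\varepsilon(v)=e^{-\pi/(2|v|)},\qquad k_c=0.42/v,\qquad k_0=1/(2v).$$
At speed $v$, the frequencies that radiate are those with $|k|>k_0$.

## 3. The approximate travelling wave

Fix an even $\chi\in C_c^\infty((-0.43,0.43))$ with $0\le\chi\le1$ and $\chi=1$ on $[-0.42,0.42]$.

**Proposition 3.1.** *For small $v>0$ there is a real function $U=U_v$, even in $x$, with*
$$(H+v^2\partial_x^2)U=U^3-E,\qquad E=(1-\chi(vD))U^3.$$
*For $4/3\le r\le4$ and $l\le2$, it satisfies*
$$\|\Pi_j\partial_v^l(U-Q)\|_{W^{2,r}}\lesssim v^{2-l}\langle j\rangle^Ce^{-\pi|j|/2},\tag{3.1}$$
$$\|(E,\partial_xE,\partial_vE)\|_{L^r}\lesssim\varepsilon^{0.415},\qquad|\langle\partial_vU,E\rangle|\lesssim\varepsilon^{0.83}.\tag{3.2}$$

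Setting $U_0=Q$ and $U_{-v}=U_v$ gives a $C^{1,1}$ family.

### 3.1. Proof of Proposition 3.1

Put $\mathcal T=\chi(vk)\mathcal R_{k,vk}$. We take $\hat U=\hat Qf$, with $f$ given by the next lemma.

**Lemma 3.2.** *For small $v>0$, the equation $f=\mathcal TB(f,f,f)$ has a real solution, even in $k$, with*
$$|\partial_v^l(f-1)|\lesssim v^{2-l}N^2\theta,\qquad l\le2.\tag{3.3}$$
*Moreover, $0\le f\lesssim1+(vh)^{1/2}$ everywhere, and $f\gtrsim1$ where $v|k|\le0.4$ and $vh\le1$.*

The equation for $U$ follows from (2.2). Since $\theta/h\lesssim h^{-1/2}\in L^4(h\,d\rho)$, the Hausdorff–Young inequality gives (3.1) with $L^4\cap L^\infty$ in place of $W^{2,r}$. Multiplying frequency blocks gives the same bound for $U^3-Q^3$ in $L^{4/3}\cap L^\infty$.

We have $U=T_vU^3$, where
$$T_v=\sum_{n\ge0}\chi(vD)(vD)^{2n}H^{-n-1}.$$
The inequality $H\ge1/4$, applied to $|F|^{r/2}$, gives $\|e^{-tH}\|_{L^r\to L^r}\le e^{-t/(rr')}$. Hence $\|H^{-1}\|_{L^r\to L^r}\le16/3$ for $4/3\le r\le4$. Since $0.43^2<3/16$, Bernstein's inequality shows that the series converges from $L^r$ to $W^{2,r}$. This remains true after applying $(v\partial_v)^l$. Also, $T_v-H^{-1}$ is $(vD)^2$ times an operator with the same bounds. Now (3.1) follows from
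$$U-Q=T_v(U^3-Q^3)+(T_v-H^{-1})Q^3.$$
Summing the block bounds over $|j|\ge k_c-1$ gives (3.2). ∎

### 3.2. Proof of Lemma 3.2

Write $f=1+\phi$. We work with real functions even in $k$, with norm
$$\|\phi\|=\sup\frac{|\phi|}{m\Theta},\qquad m=\sinh^2(KvN),\qquad\Theta=1+\epsilon_0y^{-1/2}.$$
The equation is
$$\phi=(\mathcal T1-1)+\mathcal M\phi+\mathcal T\big(3B(\phi,\phi,1)+B(\phi,\phi,\phi)\big),\qquad\mathcal M\phi=3\mathcal TB(\phi,1,1).$$

**Claim 3.3.** *There are absolute constants $\epsilon_0,k_*>0$ such that, for large $K$ and $v\le v(K)$, the following bounds hold with constants independent of $K$.*

*(i) $|\mathcal M\phi|\le\frac34\|\phi\|m\Theta$ for $|k|\ge k_*$, and $\|(1-\mathcal M)^{-1}\|\lesssim1$.*

*(ii) The bilinear map $\mathcal TB(\cdot,\cdot,1)$ has norm $O(K)$, and the trilinear map $\mathcal TB$ has norm $O(K^{3/2})$.*

**Existence.** By Lemma 2.1, $|\mathcal T1-1|\lesssim(vN)^2\Theta$, so $\|\mathcal T1-1\|\lesssim K^{-2}$. For large $K$, the contraction principle gives a solution with $\|\phi\|\lesssim K^{-2}$.

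Fix such a $K$. Then $m\approx(vN)^2$ on the support of $\chi(vk)$, and $\phi=-1$ outside it. This proves (3.3) for $l=0$ and the upper bound on $|f|$. For $l=1,2$, freeze the weight at a nearby value of $v$ and differentiate the equation. Lemma 2.1(b) gives $\|(v\partial_v)^l\phi\|\lesssim1$.

**Positivity.** Let $f_-=\max(-f,0)\le|\phi|$. Since $\mathcal T$ has a nonnegative kernel,
$$f_-\le3\mathcal TB(f_-,1+|\phi|,1+|\phi|).$$
The terms containing $\phi$ have norm $O(K^{-1})\|f_-\|$. The remaining term is $\mathcal Mf_-$, which for $|k|\ge k_*$ is at most $\frac34\|f_-\|m\Theta$. Since $|\phi|>1$ wherever $f_-\ne0$, we also have $f_-\le\|f_-\|m\Theta|\phi|$. By (3.3), this gives $\mathcal Mf_-\lesssim v^2\|f_-\|m\Theta$ for $|k|\le k_*$. Thus $\|f_-\|\le\frac45\|f_-\|$, and $f\ge0$.

**Lower bound.** By Lemma 2.1(a), we can fix $C_1\ge1$ so that, for $v|k|\le1$,
$$\mathcal R_{k,0}\mathbf 1_{\{vh\le C_1\}}\ge1-(vN/C_1)^{1/2}\mathcal R_{k,0}y^{-1/2}\ge\tfrac12.$$
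By (3.3), $f\ge1/2$ on $\{v|k|\le s,\ vh\le C_1\}$ for some absolute $s>0$. Suppose $f\gtrsim1$ on a set of this form. Then (E3), positivity and the equation give $f\gtrsim1$ on the same set with $\min(2s,0.4)$ in place of $s$. Finitely many steps finish the proof. ∎

### 3.3. Proof of Claim 3.3

We may assume $v|k|\le0.43$. Put $a=KvN\le K$ and $a_i=Kv\langle k_i\rangle$. Then
$$(m\Theta)(k_i)\le\Theta(k)\sinh^2(a_i)\max(1,a/a_i)^{1/2}.\tag{3.4}$$
If $a\ge1$, the right side is $O(K^{1/2}e^{2a_i}\Theta)$, while $\sum a_i\le a+Kv(3+d)$ and $e^{2a}\lesssim m$. If $a\le1$, it is $O(m\Theta(1+d)^2e^{2Kvd})$. Part (ii) follows from (E1) and Lemma 2.1.

For (i), consider the ratio $(m\Theta)(k_1)/(m\Theta)(k)$. Where $|k_1|>|k|$, it is at most $(1+d)^2e^{2Kvd}$, so this region contributes $O(N^{-1})$ to its expectation. Where $s=a_1/a\le1$, we use
$$\frac{\sinh(as)}{\sinh a}\le\min(s,e^{-a(1-s)}).$$
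By (3.4), the ratio is then at most $\min(s^{3/2},e^{-a(1-s)})$. Since $6\int_0^1s^{3/2}(1-s)\,ds=24/35$, (E1) and (E2) give
$$3B(m\Theta,1,1)\le\min\Big(\frac{24}{35}+o_{|k|\to\infty}(1),\ \frac C{KvN}\Big)m\Theta.$$
Lemma 2.1 gives $\mathcal T\Theta\le(1+C\epsilon_0+C_{\epsilon_0}(vN)^2)\Theta$. Choosing $\epsilon_0$ small, and then $k_*$ and $K$ large, proves the bound $3/4$.

On a bounded range of $k$, the operator $\mathcal M$ differs by $O(v^2)$ from $\mathcal M_0=3\mathcal R_{k,0}B(\cdot,1,1)$, which is compact there. Indeed, $\mathcal M_0$ depends continuously on $k$ in norm, and $G=\mathcal R_{k,0}F$ satisfies
$$-(G'/h)'=N^2h^{-3}(F-G).\tag{3.5}$$
Thus $|G'|\lesssim h^{-3/2}$ when $|F|\le\theta$ and $k$ is bounded. It follows that $1-\mathcal M$ is Fredholm of index zero.

Suppose the uniform bound on the inverse fails. Then there are parameters with $K_nv_n\to0$ and unit vectors $\phi_n$ with $\|(1-\mathcal M)\phi_n\|\to0$. The bound $3/4$ forces the norm of $\phi_n$ to be carried by $|k|\le k_*$. By compactness, a subsequence of $(K_nv_n)^{-2}\phi_n$ converges locally in $k$ to some $\phi\ne0$ with $|\phi|\le N^2\Theta$. Dominated convergence gives $\phi=\mathcal M_0\phi$, and therefore $|\phi|\lesssim N^2$. Hence $\hat Q\phi$ is the Fourier transform of a nonzero element of $\ker L$ that is even in $x$. This contradicts Lemma 2.2. ∎

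## 4. The wake and the drag

We now solve the equation linearized at $U$ with source $E$, under an outgoing condition.

**Proposition 4.1.** *For small $v>0$ there are real functions $w,S,\mathcal E$ with $E+3U^2w=S+\mathcal E$ such that $\vec w=(w,-v\partial_xw)$ satisfies*
$$\vec w(\cdot-vt)=\int_{-\infty}^te^{(t-s)A_0}\big(0,S(\cdot-vs)\big)\,ds.\tag{4.1}$$
*For $4/3\le r\le4$,*
$$\|\Pi_jw\|_{L^4\cap L^\infty}\lesssim e^{-\pi|j|/2-3(k_c-|j|)_+},\tag{4.2}$$
$$\|w\|_{W^{2,4}}+\|\partial_xw\|_{L^4}+\|S\|_{L^r}\lesssim\varepsilon^{0.415},\qquad\|\mathcal E\|_{L^r}\lesssim\varepsilon^{0.71}.\tag{4.3}$$
*The drag $\gamma(v)=-\langle S,\partial_xw\rangle$ satisfies*
$$\gamma(v)\approx v^{1/2}e^{-\pi/(2v)}.\tag{4.4}$$

### 4.1. Construction of the wake

Take a smooth even $\tilde\chi$ with values in $[0,1]$, equal to one for $0.1\le|\omega|\le1$ and supported in $0.05\le|\omega|\le2$. We solve
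$$g=\mathcal R_{k,vk}\,\mathsf s,\qquad \mathsf s=\tilde\chi(vk)\big[(1-\chi(vk))B(f,f,f)+3B(g,f,f)\big].\tag{4.5}$$
On the support of $\tilde\chi(vk)$ we have $\theta\approx1+(vh)^{1/2}$, which dominates $f$. Use the norm $\sup|g|/(\mu\theta)$, where
$$\mu(k)=e^{K'v|k|-3(k_c-|k|)_+}.$$
The ratio $\mu(k_1)/\mu(k)$ is at most $e^{-K'v(|k|-|k_1|)}$ if $|k_1|\le|k|$. Otherwise it is at most $e^{1.55d}$, provided $K'v\le0.1$. By (E1) and Lemma 2.1(c), the linear part of (4.5) has norm $O(1/K'+v)$. For a fixed large $K'$, the Neumann series gives
$$|g|\lesssim\theta e^{-3(k_c-|k|)_+},\qquad|\mathsf s|\lesssim\theta^3.$$

Set $\hat w=\hat Qg$ and $\hat S=\hat Qy^2\mathsf s$. These define real functions, by uniqueness in (4.5), and
$$S=\tilde\chi(vD)(E+3U^2w),\qquad(H+v^2\partial_x^2)w=S.$$
The Hausdorff–Young inequality gives (4.2), and the first part of (4.3) follows.

The part of $\mathcal E$ with $v|k|\ge1$ is $O(v^{-C}\varepsilon)$. By (3.1) and (4.2), the part with $v|k|\le0.1$ is bounded by
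$$v^{-C}\sum_{|j|\le 3/v}\exp\Big(-\tfrac\pi2|j|-3(k_c-|j|)_+-\tfrac\pi2(|j|-0.1/v)_+\Big).$$
The largest term occurs near $|j|=0.1/v$ and has size $\varepsilon^{0.1+1.92/\pi}$. Since $0.1+1.92/\pi>0.711$, this proves (4.3).

To prove (4.1), insert $e^{\epsilon(s-t)}$ in the integral. At $t=0$, its first component then has Fourier transform $(H_k-(vk+i\epsilon)^2)^{-1}\hat S$. Let $\epsilon\downarrow0$, using (2.3) on one side and the one-dimensional limiting absorption principle on the other. The latter holds up to the threshold because the decaying potential in (2.1) is positive.

### 4.2. Proof of (4.4)

Since $\hat S=qN^{-1}y^3\mathsf s$, Plancherel's theorem and Lemma 2.1(d) give
$$\gamma=4\pi\int_{k_0}^{2/v}k\operatorname{Im}\langle R(k,vk)\hat S,\hat S\rangle\,dk\approx\int_{k_0}^{2/v}e^{-\pi k}\sqrt{v(k-k_0)}\,|I(k)|^2\,dk,$$
where $I(k)=\int_0^\infty\mathsf e\,y^{5/2}\mathsf s\,d\rho$. The bounds on $\mathsf e$ and $\mathsf s$ give $|I|\lesssim1$, and hence the upper bound. It remains to show that $|I|\gtrsim1$ on $[k_0,k_0+1]$.

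Let $g^0$ solve (4.5) restricted to $|k|\le k_0$, and extend it by zero. In this range every kernel and source in (4.5) is nonnegative, so $g^0\ge0$. For $|k|\le k_0+1$, (E1) shows that the frequencies $|k_1|>k_0$ contribute $O(v\mu\theta^3)$ to $B(g,f,f)$. The contraction estimate therefore gives $g=g^0+O(v\mu\theta)$ for $|k|\le k_0$. Consequently, for $k_0\le k\le k_0+1$,
$$\operatorname{Re}\mathsf s\ge B(f,f,f)-Cv\theta^3.$$

The function $B(f,f,f)$ is nonnegative. By Lemma 3.2 and (E3), it is bounded below where $1\le y\le2$. The function $\mathsf e$ is positive up to $\rho_1+1/\lambda$, and is at least $1/2$ where $1\le y\le2$. Since $\lambda\lesssim\sqrt v$, the region beyond $\rho_1+1/\lambda$ contributes $o(1)$ to $I$. Thus $\operatorname{Re}I\gtrsim1$. ∎

## 5. Decay near a slowly moving soliton

Set $\mathcal K(t)=\langle t\rangle^{-1.49}$, so that $\mathcal K*\mathcal K\lesssim\mathcal K$. Given $W$ and $\xi$, define
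$$b_\pm=c'\langle W_2\pm\sqrt2W_1,Q_\xi^2\rangle,\qquad\nu=|\langle W_1,\partial_xQ_\xi\rangle|+|\langle W_2,\partial_xQ_\xi\rangle|.$$
We choose $c'$ so that $b_+=4$ when $W=\vec Y$ and $\xi=0$.

**Proposition 5.1.** *There is $\delta_1>0$ with the following property. Let $I=[T_0,T_1]$ and $|\dot\xi|\le\delta_1$. Suppose that $W\in C(I;\mathcal X)$ satisfies*
$$W(t)=e^{(t-T_0)A_0}W^0+\int_{-\infty}^te^{(t-s)A_0}\big[\mathbf 1_I(0,3Q_\xi^2W_1)+G\big](s)\,ds.$$
*Let $\Gamma\ge0$ be bounded and vanish after $T_1$. Assume that $\|G\|_{\mathcal Y}\le\Gamma$ before $T_0$, and that $\|G\|_{\mathcal Y}+\nu\le\Gamma+\delta_1\|W\|_{\mathcal X}$ on $I$. Then, for $t\in I$,*
$$\|W(t)\|_{\mathcal X}\lesssim\mathcal K(t-T_0)\|W^0\|_{\mathcal Y}+\mathcal K(T_1-t)|b_+(T_1)|+(\mathcal K*\Gamma)(t).\tag{5.1}$$

*Proof.* Let $P_\xi$ be the translate of $P$, and set
$$\mathcal V(t)W=(0,3Q_{\xi(t)}^2W_1)-2P_{\xi(t)}W.$$
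On the range of $P$, the eigenvalues of $A_Q$ are $0$ and $\pm\sqrt2$. Lemma 2.2 therefore gives, for $\tau\ge0$,
$$\|e^{\tau(A_0+\mathcal V(t))}\|_{\mathcal Y\to\mathcal X}\lesssim\langle\tau\rangle^{-3/2}.$$

Extend $W$ to $t<T_0$ by the integral alone. There $\|W\|_{\mathcal X}\lesssim\mathcal K*\Gamma$. Fix $t\in I$, and rewrite Duhamel's formula with the frozen generator $A_0+\mathcal V(t)$. Before $T_0$ the source becomes $G-\mathcal V(t)W$. On $I$ it becomes
$$G(s)+2P_{\xi(s)}W(s)+(\mathcal V(s)-\mathcal V(t))W(s).$$
The last term is controlled by
$$\langle t-s\rangle^{-3/2}\|\mathcal V(s)-\mathcal V(t)\|_{\mathcal X\to\mathcal Y}\lesssim\langle t-s\rangle^{-3/2}\min(1,\delta_1|t-s|)\le\delta_1^{0.01}\mathcal K(t-s).$$

Next, $\|P_\xi W\|_{\mathcal Y}\lesssim|b_+|+|b_-|+\nu$, and
$$\dot b_\pm=\pm\sqrt2\,b_\pm+O(\|G\|_{\mathcal Y}+|\dot\xi|\|W\|_{\mathcal X}).\tag{5.2}$$
Integrate $b_-$ forward from $T_0$ and $b_+$ backward from $T_1$. We obtain (5.1) with the additional term $C\delta_1^{0.01}\mathcal K*(\mathbf 1_I\|W\|_{\mathcal X})$. For small $\delta_1$, iteration removes this term. ∎

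## 6. Proof of Theorem 1.1

We choose $\delta_*$, then $\delta$, then $\bar v$ sufficiently small. Shift time so that the data are given at $T_0=e^{\pi/(2v_0)}$. In this section $\|W\|$ means $\|W\|_{\mathcal X}$.

### 6.1. Modulation

Let $\vec U=(U_v,-v\partial_xU_v)(\cdot-\xi)$, and let $U$ and $E$ be translated in the same way. The symplectic form
$$\Omega(V,W)=\langle V_1,W_2\rangle-\langle V_2,W_1\rangle$$
is bounded on $\mathcal Y\times\mathcal X$. By (3.1), the second derivatives of $\vec U$ in $(\xi,v)$ are bounded in $\mathcal Y$, and
$$\partial_\xi\vec U=-(\partial_xQ_\xi,0)+O(v),\qquad\partial_v\vec U=-(0,\partial_xQ_\xi)+O(v).\tag{6.1}$$
In particular, $M=\Omega(\partial_\xi\vec U,\partial_v\vec U)\approx1$. While $\vec u\in\mathcal O$, the implicit function theorem gives Lipschitz parameters $\xi(t),v(t)$ with
$$\vec u=\vec U+W,\qquad\Omega(\partial_\xi\vec U,W)=\Omega(\partial_v\vec U,W)=0,\qquad|v|+\|W\|\lesssim\delta_*.$$
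Thus $\nu\lesssim|v|\|W\|$. At $T_0$ we have $|\xi|+|v-v_0|+\|W\|_{\mathcal Y}\lesssim\delta v_0$.

With $\eta=W_1$, the equation is $\dot W=A_0W+F$, where
$$F=(0,E+3U^2\eta+3U\eta^2+\eta^3)-(\dot\xi-v)\partial_\xi\vec U-\dot v\,\partial_v\vec U.$$
The linearization $A_UW=A_0W+(0,3U^2\eta)$ is skew with respect to $\Omega$. Differentiating the equation for $U$ gives
$$A_U\partial_\xi\vec U=v\partial_\xi^2\vec U+(0,\partial_\xi E),\qquad A_U\partial_v\vec U=v\partial_\xi\partial_v\vec U+\partial_\xi\vec U+(0,\partial_vE).$$
Now differentiate the orthogonality conditions. Using (3.2), and $\langle\partial_xU,E\rangle=0$ by parity, we find
$$|\dot\xi-v|+|\dot v|\lesssim\varepsilon^{0.83}+\|W\|^2,\tag{6.2}$$
$$M\dot v=-\langle\partial_xE,\eta\rangle-3\langle U\partial_xU,\eta^2\rangle+O(\varepsilon^{0.83}\|W\|+\|W\|^3).\tag{6.3}$$
In particular, Proposition 5.1 applies to $W$ with $\Gamma=C\mathbf 1_I\varepsilon(v)^{0.415}$.

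### 6.2. The equation of motion

Set $a=0.41$ and $\mathfrak m(t)=t^{-a}+\delta v_0\mathcal K(t-T_0)$.

**Lemma 6.1.** *Suppose that $\vec u\in\mathcal O$ and $|b_+|\le\mathfrak m$ on $I=[T_0,T_1]$. Then on $I$,*
$$\big|\tfrac2\pi v\log t-1\big|\le\tfrac1{200},\qquad\|W\|\lesssim\mathfrak m.\tag{6.4}$$
*On $I'=[T_0+T_0^{1/2},\,T_1-T_1^{1/2}]$,*
$$M\dot v=-\gamma(v)+O(t^{-1.02}),\qquad\gamma(v)\ge t^{-1.01}.\tag{6.5}$$

*Proof.* By continuity, we may assume the first inequality in (6.4), provided we improve it. It implies
$$\varepsilon^{0.415}\le t^{-0.412},\qquad\varepsilon^{0.71}\le t^{-0.7},\qquad\gamma\ge t^{-1.01}.$$
Proposition 5.1 gives $\|W\|\lesssim\mathfrak m$, and (6.2) gives $|\dot\xi-v|+|\dot v|\lesssim\mathfrak m^2$.

**Step 1: comparison with the wake.** Fix $t_*\in I'$, and write $\tau=t-t_*$. A star on $U,E,w,S,\mathcal E$ indicates the speed $v_*=v(t_*)$ and the position $\xi_*(t)=\xi(t_*)+v_*\tau$. For $|\tau|\le t_*^a$ we have $\mathfrak m\lesssim t_*^{-a}$, so
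$$|v-v_*|+|\xi-\xi_*|\lesssim t_*^{-2a}\langle\tau\rangle^2.$$

Let $Z=W-\vec w_*$. On $I$, its source is $F-(0,S_*)=(0,3U^2Z_1)+G'$, where
$$G'=\big(0,\ E-E_*+\mathcal E_*+3(U^2-U_*^2)w_*+3U\eta^2+\eta^3\big)-(\dot\xi-v)\partial_\xi\vec U-\dot v\,\partial_v\vec U.$$
By (3.2) and (4.3),
$$\|G'\|_{\mathcal Y}\lesssim t_*^{-a}\min(1,t_*^{-2a}\langle\tau\rangle^2)+t_*^{-0.7}+\mathbf 1_{\{|\tau|>t_*^a\}}\mathfrak m(t).\tag{6.6}$$
Pairing the frequency blocks in (3.1) and (4.2) gives
$$|\Omega(\partial_\xi\vec U,\vec w_*)|+|\Omega(\partial_v\vec U,\vec w_*)|\lesssim v_*^{-C}e^{-1.26/v_*}\lesssim t_*^{-0.7}.$$
Hence the quantity $\nu$ associated with $Z$ is $O(t_*^{-0.7}+v\|Z\|)$. Before $T_0$, by (4.1), the source of $Z$ is $-(0,S_*)$, which is $O(t_*^{-a})$ in $\mathcal Y$.

Apply Proposition 5.1 to $Z$. Both ends of $I$ are at distance $\gtrsim t_*^{1/2}$ from $t_*$. The largest contribution comes from the first term in (6.6), and is $O(t_*^{-1.49a})$. Using also $\mathcal K*\mathcal K\lesssim\mathcal K$, we obtain
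$$\|Z(t_*)\|+\big(\mathcal K*\mathbf 1_I\|Z\|\big)(t_*)\lesssim t_*^{-0.61}.\tag{6.7}$$

**Step 2: the force.** In (6.3) at $t_*$, replace $\eta$ by $w_*$. By (6.7), the error is $O(t_*^{-1.02})$. Integration by parts in $x$ gives
$$-\langle\partial_xE,w\rangle-3\langle U\partial_xU,w^2\rangle=\langle S+\mathcal E,\partial_xw\rangle=-\gamma+O(t_*^{-1.1}).$$
This proves (6.5).

**Step 3: improvement of the bound on $v$.** Let $\Phi(v)=v^{3/2}e^{\pi/(2v)}$. By (4.4) and (6.5),
$$\frac d{dt}\Phi(v(t))\approx1\quad\text{on }I'.\tag{6.8}$$
On the initial part of $I\setminus I'$, the speed changes by $O(\delta^2v_0^2+T_0^{-0.32})$. On the final part it changes by $O(T_1^{-0.32})$. Together with $v(T_0)=(1+O(\delta))v_0$, this gives
$$\tfrac2\pi v\log t=1+O(\delta)+o_{v_0\to0}(1)$$
throughout $I$. This improves the assumed inequality. ∎

### 6.3. The unstable mode

Suppose that $T_1\ge T_0$ is the first time at which $|b_+|\ge\mathfrak m$. We claim that $b_+$ then keeps its sign and grows exponentially until $\vec u$ leaves $\mathcal O$.

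Assume, as a bootstrap hypothesis, that on $[T_1,t]$ the function $e^{-s}|b_+(s)|$ is nondecreasing and $\varepsilon^{0.415}\le\delta_*^{1/2}|b_+|$. Proposition 5.1 on $[T_0,t]$ gives $\|W(t)\|\lesssim|b_+(t)|$. By (6.2), $|v(t)-v(T_1)|\lesssim b_+(t)^2$. Since $\varepsilon^{0.415}$ is Lipschitz in $v$, it follows that
$$\varepsilon(v(t))^{0.415}\lesssim(T_0^{-0.002}+\delta_*)|b_+(t)|.$$
Then (5.2) gives $\dot b_+=(\sqrt2+O(\delta_*^{1/2}))b_+$. Both hypotheses are improved, which proves the claim.

A trapped solution is global, because the $L^4$ bound and conservation of energy bound its $\mathcal H$ norm. By the claim, it satisfies $|b_+|\le\mathfrak m$ for all time. Thus Lemma 6.1 holds with $T_1$ arbitrarily large, and (6.8) gives $\Phi(v(t))\approx t$ for large $t$. Equivalently,
$$\frac\pi{2v(t)}=\log t+\tfrac32\log\log t+O(1).$$
Since $\dot\xi=v+O(t^{-0.82})$, this proves (1.3).

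For part (ii), let $J_\pm$ be the set of $|\beta|\le\delta v_0/2$ for which $\pm b_+>\mathfrak m$ at some time before the solution leaves $\mathcal O$. These sets are relatively open, and they are disjoint by the claim. By (6.1),
$$b_+(T_0)=4\beta+O(\delta^2v_0+v_0^2),$$
so $\pm\delta v_0/2\in J_\pm$. By connectedness, some $\beta$ belongs to neither set. For this $\beta$, Lemma 6.1 gives $|v|+\|W\|\lesssim v_0$ as long as $\vec u\in\mathcal O$. The solution is therefore trapped.

### 6.4. Scattering

It remains to prove (1.2). Since $\vec U-(Q_\xi,0)\to0$ in $\mathcal H$, it suffices to show that $\int^\infty e^{-sA_0}F(s)\,ds$ converges in $\mathcal H$. Constants may now depend on the energy of $u$.

The bounds on $F$, $(0,S_*)$ and their difference obtained in $\mathcal Y$ also hold in $\mathcal H$. For the cubic term, use $\|\eta^3\|_{L^2}\lesssim\|\eta\|_{L^4}^2\|\eta\|_{H^1}$. For the other terms, use (3.1), (3.2) and (4.3). Moreover, $F$ and $(0,S_*)$ are uniformly bounded in $H^{3/2}\times H^{1/2}$.

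Interpolate between the latter space, with weight $1/200$, and $W^{1,p_1}\times L^{p_1}$, where $p_1<2$ is close to $2$. This gives a space $\mathcal Z=W^{1+\sigma,p}\times W^{\sigma,p}$ with $\sigma=1/400$, $p<2$ and $2\sigma\ge2-4/p'$. By (2.3),
$$|(e^{\tau A_0}G_1,G_2)_{\mathcal H}|\lesssim\langle\tau\rangle^{-3/2}\|G_1\|_{\mathcal Z}\|G_2\|_{\mathcal Z}.$$
The bounds from Section 6.2 hold in $\mathcal Z$ with their decay exponents multiplied by $0.995$. For the convolution bounds, this uses Jensen's inequality.

For $t>T$ with $T$ large,
$$\frac d{dt}\Big\|\int_T^te^{-sA_0}F(s)\,ds\Big\|_{\mathcal H}^2=2\int_T^t\big(e^{(t-s)A_0}F(s),F(t)\big)_{\mathcal H}\,ds.$$
Take $t_*=t$ and replace $F$ by $(0,S_*)$ in both places. By (6.6) and (6.7), the error is $O(t^{-1.01})$. Extending the integral to $-\infty$ costs $O(t^{-0.8}\langle t-T\rangle^{-1/2})$. By (4.1), the resulting expression is $2\langle-v\partial_xw,S\rangle=2v\gamma(v)$. Since $\gamma\lesssim-\dot v$,
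$$\sup_{t>T}\Big\|\int_T^te^{-sA_0}F(s)\,ds\Big\|_{\mathcal H}^2\lesssim v(T)^2+T^{-0.01}\longrightarrow0.$$
Theorem 1.1 is proved. ∎

## 7. Appendix

### 7.1. Proof of Lemma 2.1

**Part (a).** Positivity and monotonicity of the kernels follow from (2.1) and the maximum principle. The identity $H_ky=y^3$ gives $\mathcal R_{k,0}1=1$. By (3.5), $G=\mathcal R_{k,0}F$ solves
$$-G''+\tanh\rho\,G'+y^2G=y^2F=O(y^2+y^{1/2}).$$
A multiple of $C+(1+y^{1/2})^{-1}$ is a bounded supersolution. Indeed, its derivative terms are at least $\frac12y^{1/2}$ for small $y$ and are bounded for all $y$, while $Cy^2$ dominates elsewhere.

**Part (b).** The potential $\frac14-\omega^2+(k^2+\frac14)h^{-2}$ is at least $c(1+y^2)$. Using constants as supersolutions in (2.1) gives $R(k,\omega)(y^{1/2}+y)\lesssim y^{1/2}$. Now apply part (a) and the identities
$$R(k,\omega)-R(k,0)=\omega^2R(k,\omega)R(k,0),\qquad\partial_\omega R=2\omega R^2.$$

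**Part (c).** By monotonicity and conjugation, it suffices to treat $1/2\le\omega\le2$. The function $G=y^{1/2}\mathcal R_{k,\omega}F$ is the outgoing solution on $[0,\infty)$ of
$$-G''+\big((k^2+\tfrac14)h^{-2}-\lambda^2\big)G=y^{5/2}F=O(y^{5/2}+y),\qquad G'(0)=0.$$

On $[0,\rho_1]$, the potential is at least $y^2/2$. Let $G_1$ be the solution there with $G_1'(0)=G_1(\rho_1)=0$. Let $\mathsf e$ be the homogeneous solution with $\mathsf e'(0)=0$ and $\mathsf e(\rho_1)=1$. Comparison with $y^{1/2}$ and $y^{-3}$ gives $|G_1|\lesssim y^{1/2}$ and $0<\mathsf e\le(8/y)^3$. The equation on $[\rho_1-1,\rho_1]$ then gives $|G_1'(\rho_1)|\lesssim1$ and $0\le\mathsf e'(\rho_1)\lesssim1$.

On $[\rho_1,\infty)$ we have $y\approx e^{-(\rho-\rho_1)}$. Volterra iteration from infinity gives a decaying particular solution $G_2$ and a Jost solution $\mathsf j\sim e^{i\lambda(\rho-\rho_1)}$. Both are uniformly bounded with their first derivatives, and the Cauchy data of $\mathsf j$ at $\rho_1$ are uniformly Lipschitz in $\lambda$.

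Consider the Wronskian $\mathcal W=(\mathsf e'\mathsf j-\mathsf j')(\rho_1)$. At $\lambda=0$ we have $\mathsf j(\rho_1)\ge1$ and $-\mathsf j'(\rho_1)\gtrsim1$. Hence $\operatorname{Re}\mathcal W\gtrsim1$ for small $\lambda$. For all $\lambda$, the identity $\operatorname{Im}(\bar{\mathsf j}\,\mathsf j')=\lambda$ gives $|\mathcal W|\gtrsim\lambda$. Thus $|\mathcal W|\approx1$. Matching $G_1+c_1\mathsf e$ with $G_2+c_2\mathsf j$ at $\rho_1$ gives $c_1,c_2=O(1)$. Therefore $|G|\lesssim1+y^{1/2}$, which is (c).

**Part (d).** The Green function is $\mathsf e(\rho_<)\mathsf j(\rho_>)/\mathcal W$, and its imaginary part is $\lambda\mathsf e(\rho)\mathsf e(\rho')/|\mathcal W|^2$. This gives the formula. Beyond $\rho_1$, the linear growth bound on $\mathsf e$ follows by Volterra iteration. Sturm comparison gives $\mathsf e\ge\cos\lambda(\rho-\rho_1)\ge1/2$ on $[\rho_1,\rho_1+1/\lambda]$. ∎

### 7.2. Proof of Lemma 2.2

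The operator $L$ separates in Fermi coordinates:
$$L=-\partial_\rho^2-\tanh\rho\,\partial_\rho+h^{-2}\mathcal A,\qquad\mathcal A=-\partial_x^2-6\operatorname{sech}^2x.$$
The reflectionless operator $\mathcal A$ has eigenvalues $-4$ and $-1$, with eigenfunctions $\operatorname{sech}^2x$ and $\operatorname{sech}x\tanh x$. Its continuous subspace is the range of the isometry
$$JF=\int\hat F(k)\,e^{ikx}\,\frac{3\tanh^2x-3ik\tanh x-1-k^2}{(1-ik)(2-ik)}\,dk.$$
This is a finite sum of convolutions with finite measures, multiplied by bounded functions. So $J$ and $J^*$ are bounded on every $L^r$. Since $LJ=JH$, estimate (2.3) holds for $L$ on the range of $J$.

On the eigenspace $\mathcal A=-j^2$, $j=1,2$, formula (2.1) conjugates $L$ to
$$-\partial_\rho^2+\tfrac14-(j^2-\tfrac14)\operatorname{sech}^2\rho.$$
This is a Pöschl–Teller operator of index $j-\frac12$. The index is not an integer, so there is no threshold resonance. Its only even eigenfunction has eigenvalue $\frac14-(j-\frac12)^2$. This gives the eigenfunctions $\partial_xQ$ and $Q^2$ of $L$.

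For a one-dimensional Klein–Gordon equation with a rapidly decaying potential and no threshold resonance, the continuous part of the evolution decays like $\langle t\rangle^{-3/2}$ from $\langle\rho\rangle^{-3}(H^1\times L^2)$ to $\langle\rho\rangle^{3}(H^1\times L^2)$ [KK]. By duality and interpolation, the sine propagator has this decay from $\langle\rho\rangle^{-3}H^{-1/2}$ to $\langle\rho\rangle^3H^{1/2}$. Multiplication by $h^{1/2}$ maps $L^{4/3}(h\,d\rho)$ into the first of these spaces, and multiplication by $h^{-1/2}$ maps the second into $L^4(h\,d\rho)$.

Combining the three subspaces, on the range of $1-P$ the operators
$$L^{-1/2}\sin t\sqrt L,\qquad L^{-1}\cos t\sqrt L,\qquad L^{-3/2}\sin t\sqrt L$$
are $O(\langle t\rangle^{-3/2})$ from $L^{4/3}$ to $L^4$. Finally, $L$ maps $W^{2,4/3}$ to $L^{4/3}$ and $L^4$ to $W^{-2,4}$. This bounds all four entries of $e^{tA_Q}(1-P)$. ∎
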